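# An ℓ-integral derived Jacquet–Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G'=\mathrm{GL}_m(D)$ be an inner form of $G=\mathrm{GL}_n(F)$, with $F$ a $p$-adic field, and let $\ell\neq p$ be prime to $[\mathrm{GL}_n(\mathbb F_q):\mathrm{GL}_m(\mathbb F_{q^{n/m}})]$. We prove that, at every mod $\ell$ Langlands parameter, the category of $\ell$-integral smooth representations of $G'$ is derived equivalent to an explicit Serre subcategory of that of $G$. The subcategory is defined by a semistability condition on Jacquet modules. The equivalence comes from the cohomology of a Rapoport–Zink tower, preserves all extension groups, and lifts the Jacquet–Langlands character identity up to sign. The method also gives derived equivalences between inner forms of other groups, such as $\mathrm{SO}_{2n+1}$ and $E_7$.

## 1. Main results

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $\mathbb F_q$ and Weil group $W$. Let $D$ be a central division algebra over $F$ of dimension $d^2>1$. Put $n=md$, $G=\mathrm{GL}_n(F)$ and $G'=\mathrm{GL}_m(D)$. Then $G'$ is the automorphism group of a semistable bundle of rank $n$ on the Fargues–Fontaine curve, whose slope $s\in(0,1)$ has denominator $d$. The groups $G$, $G'$ and $W$ act on the cohomology of the associated Rapoport–Zink tower. For $s=1/n$ this is the Lubin–Tate tower.

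Fix a prime $\ell\ne p$. Let $k=\overline{\mathbb F}_\ell$ and let $\mathcal O$ be the ring of integers of $\breve{\mathbb Q}_\ell(\sqrt q)$.

The Jacquet–Langlands correspondence [DKV] is a statement about characters, as are its extensions to Grothendieck groups [Ba] and to characteristic $\ell$ [D2, MS2]. For supercuspidal $k$-representations, Dat [D1] proved more: the Lubin–Tate cohomology makes their blocks equivalent to blocks of $D^\times$. In other blocks $G$ generally has more irreducible representations than $G'$, and the cohomology occupies several degrees. We show that an equivalence still exists, once one passes to derived categories and imposes a stability condition on the side of $G$.

### 1.1 Modulo ℓ

An irreducible smooth $k$-representation of $G$ or $G'$ has a *parameter* $x$, a semisimple $n$-dimensional $k$-representation of $W$ [FS]. For $G$ it is the parameter of Vignéras [V]. Write $y\le x$ if $y$ is a direct summand of $x$. Let $\nu$ be the norm character of $W$. A *segment* is a representation $\sigma\oplus\sigma\nu\oplus\dots\oplus\sigma\nu^{j-1}$ with $\sigma$ irreducible and $j\geq1$.

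**Definition.** A *weight* on $x$ is an additive $\mathbb Z$-valued function $\theta$ on the summands of $x$. It is *balanced* if $\theta(x)=sn$ and
$$|\theta(\Delta)-s\dim\Delta|<1\quad\text{for every segment }\Delta\le x .$$
An irreducible $k$-representation $\pi$ of $G$ with parameter $x$ is *$\theta$-semistable* if the following holds. Whenever $\pi_1\otimes\pi_2$ is a constituent of the normalized Jacquet module of $\pi$ for a standard maximal parabolic, the parameter $y$ of $\pi_1$ satisfies $\theta(y)\le s\dim y$.

Let $\mathcal F_x(G')$ be the category of finite length smooth $k$-representations of $G'$ whose constituents have parameter $x$. Define $\mathcal F_x^\theta(G)$ in the same way, asking also that the constituents be $\theta$-semistable.

**Theorem 1.**

*(i) If $\theta$ is a balanced weight on $x$, there is an equivalence*
$$J:\ \mathcal D^b(\mathcal F_x(G'))\xrightarrow{\ \sim\ }\mathcal D^b(\mathcal F^\theta_x(G)).$$
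*It induces isomorphisms $\mathrm{Ext}^i_{G'}(\rho,\rho')\simeq\mathrm{Ext}^i_G(J\rho,J\rho')$, where extensions are computed among all smooth $k$-representations.*

*(ii) If $\ell\nmid[\mathrm{GL}_n(\mathbb F_q):\mathrm{GL}_m(\mathbb F_{q^d})]$, the parameter of every irreducible $k$-representation of $G'$ has a balanced weight.*

Some comments on scope and on earlier work:

- The hypothesis of (ii) says that the order of $q$ modulo $\ell$ is a multiple of $d$ or exceeds $n$. It allows non-banal primes and non-abelian Sylow $\ell$-subgroups. Some restriction is needed: §3.3 shows that no such equivalence exists at the parameter of the trivial representation when $n=2$ and $\ell$ is an odd divisor of $q-1$. We do not claim that a balanced weight is necessary in general.
- For $x$ irreducible and $s=1/n$, every representation is semistable and one is in the situation of [D1, 3.2.5]. Nguyen [N] and, integrally, Zou [Z] compare inner forms by letting line bundles act on sheaves on $\mathrm{Bun}_n$. They assume that the constituents of $x$ are distinct and pairwise unlinked. We use the same kind of line bundle at parameters where these assumptions fail. We use no case of the categorical Langlands conjecture (for which see [HM]).
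- Our semistability is modelled on that of King [K] and on the semicuspidal modules of quiver Hecke algebras [McN]. The balancing inequality was suggested by the window categories of [HLS]. Over finite fields, the analogous derived equivalences are Broué's, obtained from Deligne–Lusztig varieties; see [BR].

**Example.** Let $n=2$, let $\ell$ be an odd divisor of $q+1$, and let $x$ be the parameter of the trivial representation. Then $D^\times$ has two irreducible representations with parameter $x$. The group $G$ has three: two characters and a cuspidal representation. The semistable ones are the cuspidal representation and one of the characters.

### 1.2 In families

Let $Z$ be the ring of functions on the component through $x$ of the stack of Langlands parameters over $\mathcal O$, and let $R$ be its completion at $x$. The ring $Z$ acts on the corresponding direct factor of the category of smooth $\mathcal O$-representations. Let $\mathrm{Rep}_R(G)$ be the category of smooth $R$-representations in this factor on which the two actions of $Z$ agree, and define $\mathrm{Rep}_R(G')$ likewise. These categories contain all lifts of representations with parameter $x$ to complete noetherian local $\mathcal O$-algebras with residue field $k$. Let $\mathrm{Rep}_R^\theta(G)$ consist of the objects all of whose irreducible subquotients are $\theta$-semistable.

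**Theorem 2.** *If $\theta$ is balanced, there is an $R$-linear equivalence*
$$J:\ \mathcal D(\mathrm{Rep}_R(G'))\xrightarrow{\ \sim\ }\mathcal D(\mathrm{Rep}^\theta_R(G))$$
*with the following properties.*

*(i) The target embeds fully faithfully in $\mathcal D(\mathrm{Rep}_R(G))$.*

*(ii) Up to a shift, $J$ is a direct summand of the functor defined by the cohomology complex of the Rapoport–Zink tower.*

*(iii) Let $\rho$ be an integral irreducible representation of $G'$ over an algebraic closure of $\mathcal O[1/\ell]$, with parameter lifting $x$. On matching regular elliptic elements, the character of $\sum(-1)^iH^i(J\rho)$ equals that of $\rho$, up to a sign depending only on $\rho$.*

Concretely, $\mathrm{Rep}_R(G)$ and $\mathrm{Rep}_R(G')$ are the module categories of finite $R$-algebras $H$ and $H'$. The theorem says that $H'$ is derived equivalent to the quotient $H/HeH$, where $e$ is the idempotent attached to the unstable simple modules.

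For the Lubin–Tate tower there is a criterion that does not mention $\ell$. If $s=1/n$ and $\sigma$ occurs exactly once in $x$, the multiplicity of $\sigma$ is a balanced weight. Hence:

**Corollary.** *In this case a direct summand of the Lubin–Tate cohomology complex induces a derived equivalence between $\mathrm{Rep}_R(D^\times)$ and the category of those objects of $\mathrm{Rep}_R(G)$ for which $\sigma$ never occurs in the parameter of the first block of a proper Jacquet module.*

### 1.3 Other groups

Let $\mathbf G$ be a split reductive group with connected centre, and let $x:W\to\hat{\mathbf G}(k)$ be a semisimple parameter. For a basic $b\in B(\mathbf G)$, define $\mathrm{Rep}_R(G_b)$ as above. Let $\kappa(b)\in X^*(Z(\hat{\mathbf G}))$ be the Kottwitz invariant.

**Theorem 3.** *Let $V$ be a representation of $\hat{\mathbf G}$ over $\mathcal O$ with central character $\omega$, such that $V_k$ is self-dual. Suppose that $V\circ x$ has a self-dual irreducible constituent of odd multiplicity. If $b,b'$ are basic and $\kappa(b')=\kappa(b)+\omega$, then $\mathrm{Rep}_R(G_b)$ and $\mathrm{Rep}_R(G_{b'})$ are derived equivalent.*

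This holds for every $\ell\neq p$. It applies to the two inner forms of $\mathrm{SO}_{2n+1}$, with $\dim V=2n$, and to those of adjoint $E_7$, with $\dim V=56$.

*Organization.* Section 2 constructs line bundles on the stack of parameters and computes how they move constant terms (Proposition 2.3.2). Theorem 3 follows directly. Section 3 shows that, for a balanced weight, the displacement is too small to reach an unstable bundle, and deduces Theorems 1 and 2. Appendix A contains the geometric input and Appendix B the representation theory.

## 2. Line bundles and constant terms

In this section $\mathbf G$ is split with connected centre. The same is then true of its Levi subgroups.

### 2.1 Completed categories

**2.1.1.** Let $\mathcal X$ be the component through $x$ of the stack of parameters over $\mathcal O$. Let $Z=\mathcal O(\mathcal X)$, let $\mathfrak m\subset Z$ be the ideal of $x$, and let $\mathcal B$ be the corresponding direct factor of $\mathcal D_{\rm lis}(\mathrm{Bun}_{\mathbf G},\mathcal O)$. Write $i_b$ for the inclusion of a stratum. We use the following results.

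- **(F1)** For each $b$ and each open pro-$p$ subgroup $K\subset G_b$, the functor $B\mapsto(i_b^*B)^K$ is corepresented by a compact object $A^b_K$. These objects generate $\mathcal B$, and compact objects have compact stalks [FS, VII.7].
- **(F2)** $\mathrm{Perf}(\mathcal X)$ acts on $\mathcal B$ and preserves compact objects. For $U\in\mathrm{Rep}(\hat{\mathbf G}^I)$, the associated bundle with its $W^I$-action acts as the Hecke operator $T_U$, naturally in $U$ and $I$ [FS, X.0.1]. On any finite union of components, excursion functions generate all functions [FS, VIII.3.6].
- **(F3)** On the stratum $b$, the ring $Z$ acts through the excursion operators of $G_b$, via the Levi embedding with an unramified twist. Excursion operators are compatible with products, central characters and normalized parabolic induction [FS, IX.6, IX.7].
- **(F4)** Finitely generated smooth representations are admissible over the excursion algebra. Levi embeddings induce finite maps of coarse moduli spaces of parameters [DHKM, Thm. 1.2 and its proof, Cor. 1.8].

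It follows that $\mathrm{Ext}^*(C,C')$ is a finite $Z$-module for compact $C,C'\in\mathcal B$.

**2.1.2.** Let $\mathcal B_R$ be the category of $R$-modules in the $Z$-linear category $\mathcal B$. For $b$ basic, the objects extended by zero from the open stratum $b$ are generated by the compact objects $R\otimes_Z i_{b!}\,\text{c-Ind}_K^{G_b}\mathcal O$. Since $R$ is flat over $Z$, their $R\mathrm{Hom}$'s lie in degree $0$. So this subcategory is $\mathcal D(\mathrm{Rep}_R(G_b))$.

By (F4) and the depth decomposition [D3, Appendix], $\mathrm{Rep}_R(G_b)$ is a product of module categories over finite $R$-algebras. These algebras are flat over $\mathcal O$. The simple objects are the irreducible $k$-representations with parameter $x$.

### 2.2 The line bundle attached to an idempotent

**2.2.1.** Let $V$ be a representation of $\hat{\mathbf G}$ on a finite free $\mathcal O$-module. Let $t\in\mathcal O[W]$ act as an idempotent on each irreducible constituent of $V\circ x$. By the density theorem, the ranks of these idempotents can be prescribed at will. For a representation $v$ built from these constituents, let $\theta_t(v)$ be the multiplicity of the eigenvalue $1$ of $t$ on $v$.

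Put $h=\theta_t(V\circ x)$, $U=\Lambda^hV$ and $N=\mathrm{rk}\,U$. Let $u=\Lambda^h(t)$, an endomorphism of the bundle $U$ on $\mathcal X$. Its characteristic polynomial has coefficients in $Z$ and is congruent to $T^{N-1}(T-1)$ modulo $\mathfrak m$. By Hensel's lemma, the simple root cuts out a line bundle $L_t$ on $\mathcal X_R$, which is a direct summand of $U$.

Let $t^*$ be the image of $t$ under $\gamma\mapsto\gamma^{-1}$. Applied to $(V^\vee,t^*)$, the construction replaces $u$ by its transpose, so it yields $L_t^{-1}$. By flat base change, $\mathrm{Perf}(\mathcal X)\otimes_ZR$ is a full tensor subcategory of $\mathrm{Perf}(\mathcal X_R)$. Therefore $L_t$ and $L_{t^*}$ act on $\mathcal B_R$ as mutually inverse equivalences.

Let $S$ be a simple object of $\mathrm{Rep}_R(G_b)$. Then $\mathfrak m$ kills $A=i_{b!}S$, and hence $T_UA$. By Cayley–Hamilton, $u^N$ is an idempotent on $T_UA$, and
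$$L_t*A=u^N\,T_UA .$$
In particular $L_t*A$ can be computed with coefficients in $k$.

**2.2.2.** Call an endomorphism of the bundle $U$ *elementary* if it has the form $\beta\gamma\alpha$, where $U'\in\mathrm{Rep}(\hat{\mathbf G}^I)$, $\gamma\in W^I$, and $\alpha:U\to U'$, $\beta:U'\to U$ are equivariant for the diagonal $\hat{\mathbf G}$. For the trivial representation these are the excursion functions.

The endomorphism $u$ is a linear combination of elementary ones. Indeed, if $t=\sum_{i\in I}c_i\gamma_i$, then
$$u=\sum_{\sum j_i=h}\Big(\prod_ic_i^{j_i}\Big)\,\beta_j\circ(\gamma_i)_{i\in I}\circ\alpha_j ,$$
where $\alpha_j:\Lambda^hV\to\boxtimes_i\Lambda^{j_i}V$ is the comultiplication and $\beta_j$ is the multiplication.

### 2.3 Effect on constant terms

**2.3.1.** Let $P$ be a parabolic subgroup with Levi quotient $M$, and let $\mathfrak n$ be the Lie algebra of its unipotent radical. With coefficients in $k$, put $\mathrm{CT}=\mathfrak q_!\mathfrak p^*$ for the diagram
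$$\mathrm{Bun}_{\mathbf G}\xleftarrow{\ \mathfrak p\ }\mathrm{Bun}_P\xrightarrow{\ \mathfrak q\ }\mathrm{Bun}_M$$
(see [HHS], and [GHW] for $\mathfrak q_!$).

We make two conventions. First, the Satake equivalence matches constant terms with restriction to $\hat M$ up to an unramified twist $W\to Z(\hat M)$ [FS, IX.7.1]. We include this twist in the spectral action on $\mathrm{Bun}_M$. Second, we identify $\pi_0(\mathrm{Bun}_M)$ with $X^*(Z(\hat M))$ in such a way that a Hecke operator with central character $\chi$ moves the component $\kappa$ to $\kappa+\chi$. Write $U=\bigoplus U_\chi$ for the weight decomposition under $Z(\hat M)$.

By Proposition A.1, $\mathrm{CT}(T_UA)$ has a finite filtration whose graded pieces are shifts of $T_{U_\chi}\mathrm{CT}(A)$. Elementary endomorphisms preserve this filtration. On the piece $\chi$ they act through the endomorphism of the bundle $U_\chi$ given by the same formula.

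Taking $U$ trivial, we see that $Z$ acts on $\mathrm{CT}(A)$ through the functions on parameters for $M$. Suppose that $\mathfrak m$ kills $A$. Then (F4) gives a finite decomposition
$$\mathrm{CT}(A)=\bigoplus_y\mathrm{CT}(A)_y .$$
Here $y$ runs over the semisimple $\hat M$-parameters above $x$, and a power of the maximal ideal $\mathfrak m_y$ kills $\mathrm{CT}(A)_y$. Put
$$w(y)=\sum_\chi\theta_t(V_\chi\circ y)\,\chi\ \in X^*(Z(\hat M)).$$

**2.3.2. Proposition.** *Let $A$ be killed by $\mathfrak m$, and let $B=u^NT_UA$. If $\mathrm{CT}(B)_y$ is non-zero on the component $\kappa+w(y)$, then $\mathrm{CT}(A)_y$ is non-zero on the component $\kappa$.*

*Proof.* The object $\mathrm{CT}(B)_y$ is the image of the idempotent $u^N$ on $\mathrm{CT}(T_UA)_y$. The latter is filtered by shifts of the objects $T_{U_\chi}(\mathrm{CT}(A)_y)$.

At the point $y$, the eigenvalues of $t$ on $V_\chi$ are $0$ and $1$, the second with multiplicity $\theta_t(V_\chi\circ y)$. These multiplicities add up to $h$. So $\Lambda^h(t)$ has exactly one non-zero eigenvalue at $y$, and it occurs in $U_{w(y)}$.

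For $\chi\ne w(y)$, the characteristic polynomial of $u$ on $U_\chi$ is thus a power of $T$ modulo $\mathfrak m_y$. Hence $u$ is nilpotent on the piece $\chi$. If $\mathrm{CT}(A)_y$ vanishes on $\kappa$, the piece $\chi=w(y)$ vanishes on $\kappa+w(y)$. On that component the idempotent $u^N$ is then nilpotent, hence zero. ∎

**2.3.3. Lemma.** *Let $\mathcal E_P$ be a $P$-bundle over a geometric point such that $\mathcal E_P\times^P\mathfrak n$ has only positive slopes. Then the stalk of $\mathrm{CT}(B)$ at $\mathcal E_M$ is a shift of the stalk of $B$ at $\mathcal E_{\mathbf G}$.*

*Proof.* Bundles with positive slopes have no $H^1$. So the fibre of $\mathfrak q$ at $\mathcal E_M$ is the classifying stack of a successive extension of positive Banach–Colmez spaces. Every complex on this stack is constant [FS, V.2.1], and the compactly supported cohomology of the constant sheaf is a shift of $k$. Apply base change. ∎

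### 2.4 Proof of Theorem 3

Let $\sigma$ be the given constituent. Choose $t$ of rank one on $\sigma$ and zero on the other constituents. Then $h$ is odd, so $L_t$ shifts components by $\omega$. As $V_k$ and $\sigma$ are self-dual, $\sigma$ has the same multiplicity in $V_\chi\circ y$ and in $V_{-\chi}\circ y$. Hence $2w(y)=0$ for all $P$ and $y$.

Let $S$ be a simple object of $\mathrm{Rep}_R(G_b)$, and suppose that $B=L_t*i_{b!}S$ has a non-zero stalk at an unstable bundle. Apply Lemma 2.3.3 to its Harder–Narasimhan reduction. We find that $\mathrm{CT}(B)$ is non-zero on a component where $\mathcal E_P\times^P\mathfrak n$ has positive degree. This degree is a homomorphism on $\pi_0(\mathrm{Bun}_M)$, so it kills $w(y)$. By Proposition 2.3.2, $\mathrm{CT}(i_{b!}S)$ is also non-zero on such a component. This is impossible, since the adjoint bundle of $\mathcal E_b$ is semistable of slope $0$.

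For non-basic $c$, the functor $A\mapsto R\mathrm{Hom}(A^c_K,L_t*i_{b!}A)$ therefore kills all simple objects. By Lemma B.2.1, applied in each depth, it vanishes. So $L_t$ maps $\mathcal D(\mathrm{Rep}_R(G_b))$ into $\mathcal D(\mathrm{Rep}_R(G_{b'}))$. The same argument applies to its inverse $L_{t^*}$. ∎

## 3. The semistable part

We return to $\mathbf G=\mathrm{GL}_n$ and fix a balanced weight $\theta$. Let $b$ be the semistable bundle of slope $s$, and $1$ the trivial bundle.

### 3.1 Irreducible representations

Each constituent $\sigma$ of $x$ is a segment, so $0\le\theta(\sigma)\le\dim\sigma$. Take for $V$ the standard representation and choose $t$ with $\theta_t=\theta$. One of $L_t$, $L_{t^*}$ raises the degree of bundles by $\theta(x)=sn$. Call it $L^+$, and call its inverse $L^-$.

Let $A$ be a complex of $k$-sheaves killed by $\mathfrak m$, let $0\neq y<x$, and let $a\in\mathbb Z$. Consider the constant term along subbundles of rank $\dim y$. We say that $(y,a)$ *occurs in* $A$ if $\mathrm{CT}(A)_{(y,x-y)}$ is non-zero on a component where the subbundle has degree $a$.

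**3.1.1. Lemma.**

*(i) If $(y,a)$ occurs in $L^\pm*A$, then $(y,a\mp\theta(y))$ occurs in $A$.*

*(ii) If $A$ is supported on semistable bundles of slope $\lambda$ and $(y,a)$ occurs in $A$, then $a\le\lambda\dim y$.*

*(iii) For $\pi$ irreducible, $(y,0)$ occurs in $i_{1!}\pi$ if and only if the normalized Jacquet module of $\pi$ has a constituent $\pi_1\otimes\pi_2$ with $\pi_1$ of parameter $y$.*

*(iv) Suppose that $A$ has a non-zero stalk at an unstable bundle of maximal slope $\lambda$. Then there are segments $\Delta_i\le x$ such that each $a_i=\lambda\dim\Delta_i$ is an integer and $(\bigoplus\Delta_i,\sum a_i)$ occurs in $A$.*

*Proof.* Part (i) is Proposition 2.3.2, and (ii) is the definition of a semistable bundle.

(iii) A subbundle of degree $0$ of the trivial bundle is trivial, with trivial quotient. So on this component $\mathrm{CT}$ is the Jacquet functor, twisted by a power of the modulus character. A constituent of the normalized Jacquet module with parameter $(z_1,z_2)$ therefore lies in the summand indexed by $(z_1\xi_1,z_2\xi_2)$, where $\xi_1,\xi_2$ are unramified characters independent of $\pi$ and $x$. Both pairs have sum $x$, by (F3) and 2.3.1. Taking for $\pi$ a principal series in general position gives $\xi_1=\xi_2=1$.

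(iv) Let $\mathcal E_1\subset\mathcal E$ be the first step of the Harder–Narasimhan filtration. By Lemma 2.3.3, some $\mathrm{CT}(A)_{(y,x-y)}$ has a non-zero stalk at $(\mathcal E_1,\mathcal E/\mathcal E_1)$. Choose an irreducible subquotient $\tau_1\otimes\tau_2$ of the cohomology of this stalk. By (F3), $y$ is an unramified twist of the parameter of the representation $\tau_1$ of $\mathrm{Aut}(\mathcal E_1)$. Now use Lemma B.1.1. ∎

**3.1.2. Proposition.** *Let $\rho$ and $\pi$ be irreducible $k$-representations of $G'$ and $G$ with parameter $x$.*

*(i) $L^-*i_{b!}\rho$ is supported on the trivial bundle.*

*(ii) All irreducible subquotients of its cohomology are $\theta$-semistable.*

*(iii) If $\pi$ is $\theta$-semistable, then $L^+*i_{1!}\pi$ is supported on $b$.*

*Proof.* (i) The object lives on bundles of degree $0$. If it has a non-zero stalk at an unstable one, Lemma 3.1.1(iv) gives $(y,a)=(\bigoplus\Delta_i,\sum a_i)$ with all $a_i\ge1$. Then $(y,a+\theta(y))$ occurs in $i_{b!}\rho$. Since $\theta(\Delta_i)>s\dim\Delta_i-1$, we have
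$$a+\theta(y)=\sum\big(a_i+\theta(\Delta_i)\big)>s\dim y .$$
This contradicts Lemma 3.1.1(ii).

(ii) Suppose that $y$ appears in the first block of a Jacquet module of such a subquotient. The Jacquet functor is exact, so $(y,0)$ occurs in $L^-*i_{b!}\rho$. Then $(y,\theta(y))$ occurs in $i_{b!}\rho$, and hence $\theta(y)\le s\dim y$.

(iii) The object lives on bundles of slope $s$. If it has a non-zero stalk at an unstable one, we get $(y,a)=(\bigoplus\Delta_i,\sum a_i)$ with
$$a_i>s\dim\Delta_i>\theta(\Delta_i)-1 .$$
As $a_i$ is an integer, $a_i\ge\theta(\Delta_i)$. So $a\ge\theta(y)$. But $(y,a-\theta(y))$ occurs in $i_{1!}\pi$, which forces $a\le\theta(y)$. Thus $(y,0)$ occurs in $i_{1!}\pi$, with $\theta(y)=a>s\dim y$. This contradicts the semistability of $\pi$. ∎

### 3.2 Proofs of Theorems 1 and 2

**3.2.1. The equivalence.** By Lemma B.1.1, we can write $\mathrm{Rep}_R(G)=\mathrm{Mod}\,H$ and $\mathrm{Rep}_R(G')=\mathrm{Mod}\,H'$ for finite $R$-algebras $H$ and $H'$. Let $\mathcal D^\theta\subset\mathcal D(H)$ consist of the complexes with cohomology in $\mathrm{Rep}^\theta_R(G)$.

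Let $c$ be unstable, and let $Q$ be the projective cover of an unstable simple $H$-module. By Proposition 3.1.2, Lemma B.2.1 applies to each of the following functors:

- $R\mathrm{Hom}(A_K^c,L^-*i_{b!}(-))$, with all simple $H'$-modules;
- $R\mathrm{Hom}_{\mathcal B_R}(i_{1!}Q,L^-*i_{b!}(-))$, with all simple $H'$-modules;
- $R\mathrm{Hom}(A_K^c,L^+*i_{1!}(-))$, with the semistable simple $H$-modules.

The finiteness hypothesis of that lemma holds by 2.1.1. We conclude that $L^-$ maps $\mathcal D(H')$ into $\mathcal D^\theta$ and that $L^+$ maps $\mathcal D^\theta$ into $\mathcal D(H')$. These functors are mutually inverse, so
$$J=i_1^*\,L^-*i_{b!}:\ \mathcal D(H')\xrightarrow{\ \sim\ }\mathcal D^\theta .$$
Proposition B.3.1 identifies $\mathcal D^\theta$ with $\mathcal D(\mathrm{Rep}_R^\theta(G))$. This gives the equivalence of Theorem 2 and property (i).

By construction, $J$ is a summand of $i_1^*T_Ui_{b!}$ for the minuscule representation $U=\Lambda^{sn}V$ or its dual. By [FS, IX.3], this is property (ii).

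**3.2.2. Characters.** Let $\bar K$ be the coefficient field of $\rho$ and $\tilde x$ its parameter. An $R$-linear derived equivalence of finite $R$-algebras preserves complexes with finite-dimensional total cohomology over $\bar K$. So $J\rho$ has cohomology of finite length, with parameter $\tilde x$.

Some unit $z\in Z$ acts on both categories as a fixed uniformizer in the centre, and $H$, $H'$ are flat over $\mathcal O[z^{\pm1}]$. Base change $J$ along the map $\mathcal O[z^{\pm1}]\to\bar K$ given by $\rho$. It remains fully faithful. Hence it preserves the Euler–Poincaré pairing $\mathrm{EP}$, computed among representations on which the uniformizer acts by this scalar.

On either group, the standard modules with parameter $\tilde x$ form a basis of the Grothendieck group at $\tilde x$. They are all properly induced, with one exception when $\tilde x$ is a segment. The exceptions are essentially square-integrable representations $\delta'$ and $\delta=\mathrm{JL}(\delta')$. Properly induced representations have zero character on regular elliptic elements and lie in the radical of $\mathrm{EP}$, while $\mathrm{EP}(\delta,\delta)=\mathrm{EP}(\delta',\delta')=1$ [SS]. So the coefficients of $\delta'$ in $[\rho]$ and of $\delta$ in $[J\rho]$ have the same square. Property (iii) now follows from [DKV]. ∎

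**3.2.3. Proof of Theorem 1.** The algebras $H'$, $H$ and $H/HeH$ are flat over $\mathcal O$, the last by Proposition B.3.1. Base change to $k$ therefore gives
$$\mathcal D(H'\otimes k)\simeq\mathcal D\big((H/HeH)\otimes k\big)\hookrightarrow\mathcal D(H\otimes k).$$
The equivalence preserves complexes whose total cohomology has finite length, because this can be tested on $\mathrm{Hom}$'s from compact objects. By the Artin–Rees lemma, such complexes form the bounded derived category of finite length modules. Finally, $R$ is flat over $Z$, and $R\otimes_Z-$ does not change these modules. So their extension groups are those computed among all smooth $k$-representations. This proves (i). Part (ii) is Lemma B.1.2. ∎

### 3.3 A case without an equivalence

Let $n=2$, let $\ell$ be an odd divisor of $q-1$, and let $x$ be the parameter of the trivial representation. Then $x=\sigma\oplus\sigma$ has no balanced weight.

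The irreducible representations of $G$ with parameter $x$ are the two summands of $\mathrm{Ind}_B^G1=1\oplus\mathrm{St}$. They are self-dual and have the same Jacquet module. Frobenius reciprocity then gives
$$\dim\mathrm{Ext}^i_G(\mathrm{St},\mathrm{St})=\dim\mathrm{Ext}_G^i(1,1)=\dim H^i(G,k).$$
The action on the tree shows that $H^*(G,k)$ surjects onto $H^*(\mathbb F_q^\times\times\mathbb F_q^\times,k)^{S_2}$. So these dimensions are unbounded.

On the other hand, $D^\times$ is an extension of $\mathbb Z$ by a compact group with cyclic Sylow $\ell$-subgroup. So the self-extension groups of any bounded finite length complex have bounded dimension. Thus Theorem 1(i) fails here for every choice of Serre subcategory.

## Appendix A. Constant terms of Hecke operators

We keep the notation of 2.3.1. The following argument is standard in the geometric Langlands theory [BG], and a special case appears in the proof of [FS, IX.7.2]. A compatibility of this kind is announced in [HHS]. We prove the form we need.

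**A.1. Proposition.** *Let $U\in\mathrm{Rep}_k(\hat{\mathbf G}^I)$ and $A\in\mathcal D(\mathrm{Bun}_{\mathbf G},k)$. On $\mathrm{Bun}_M\times(\mathrm{Div}^1)^I$, the complex $\mathrm{CT}(T_UA)$ has a finite filtration indexed by the weights $\chi$ of the diagonal $Z(\hat M)$. Its graded pieces are $T_{U_\chi}\mathrm{CT}(A)[n_\chi]$, with $n_\chi$ depending only on $\chi$. The filtration and these identifications are natural in $A$, $U$ and $I$.*

*Proof.* We have $T_UA=h_{2!}(h_1^*A\otimes\mathcal S_U)$, where $h_1,h_2$ are the projections from the Hecke stack $\mathrm{Hck}^I_{\mathbf G}$ and $\mathcal S_U$ is the Satake sheaf. By base change, $\mathrm{CT}(T_UA)$ is the $!$-pushforward of $h_1^*A\otimes\mathcal S_U$ from
$$Y=\mathrm{Hck}^I_{\mathbf G}\times_{h_2,\mathrm{Bun}_{\mathbf G}}\mathrm{Bun}_P .$$

Locally on $\mathrm{Bun}_P\times(\mathrm{Div}^1)^I$, the map $\mathrm{Hck}^I_P\to Y$ is $\mathrm{Gr}^I_P\to\mathrm{Gr}^I_{\mathbf G}$. By [FS, VI.3.1], the open and closed pieces $\mathrm{Hck}_P^{I,\chi}$ therefore stratify $Y$. Finitely many of them meet the support of $\mathcal S_U$. Fix a total order on the $\chi$ that refines the closure order. Excision gives a filtration whose piece $\chi$ is the $!$-pushforward of $h_1^*\mathfrak p^*A\otimes\mathcal S_U$ along
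$$\mathrm{Hck}^{I,\chi}_P\xrightarrow{\ f\ }\mathrm{Bun}_P\times_{\mathrm{Bun}_M,h_1}\mathrm{Hck}_M^{I,\chi}\xrightarrow{\ g\ }\mathrm{Hck}_M^{I,\chi}\xrightarrow{\ h_2\ }\mathrm{Bun}_M\times(\mathrm{Div}^1)^I .$$

The map $f$ is a base change of $L^+P\backslash\mathrm{Gr}^I_P\to L^+P\backslash\mathrm{Gr}^I_M$. The compatibility of the Satake equivalence with constant terms [FS, VI.7.13, VI.9.6, IX.7.1] gives
$$f_!\mathcal S_U=g^*\mathcal S_{U_\chi}[n_\chi].$$
The map $g$ is a base change of $\mathfrak q$. So $g_!$ sends the pullback of $\mathfrak p^*A$ to $h_1^*\mathrm{CT}(A)$. The projection formula now identifies the piece $\chi$ with $T_{U_\chi}\mathrm{CT}(A)[n_\chi]$.

Each step is natural in $A$ and $U$, and commutes with pullback along the maps $(\mathrm{Div}^1)^{I'}\to(\mathrm{Div}^1)^I$. Since everything takes place over $(\mathrm{Div}^1)^I$, it is also $W^I$-equivariant. ∎

## Appendix B. Segments, projective covers and semistable representations

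### B.1 Segments and balanced weights

**B.1.1. Lemma.** *Let $\mathcal E$ be a semistable bundle of slope $\lambda$. The parameter of an irreducible $k$-representation of $\mathrm{Aut}(\mathcal E)$ is a sum of segments $\Delta$ with $\lambda\dim\Delta\in\mathbb Z$. Only finitely many irreducible representations have a given parameter.*

*Proof.* The group $\mathrm{Aut}(\mathcal E)$ is a general linear group over a division algebra whose index is the denominator of $\lambda$. By (F3), it suffices for the first claim to show that the parameter of a supercuspidal representation of such a group is a segment.

A supercuspidal representation lifts to a cuspidal $\overline{\mathbb Q}_\ell$-representation [MS1]. By [HKW, Thm. 1.0.3], the parameter of the lift is $\tilde\sigma\oplus\dots\oplus\tilde\sigma\nu^{j-1}$ with $\tilde\sigma$ irreducible. It is therefore enough to check that the reduction of $\tilde\sigma$ is either irreducible or a multiple of the sum of a $\nu$-orbit.

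The equivalence of [D1, B.3.2] commutes with reduction and with twisting by $\nu$. It reduces us to the group $\mathbb Z_\ell\rtimes\mathbb Z$, where the generator acts by a power $q'$ of $q$. An irreducible smooth representation of this group is induced from a character of $\mathbb Z_\ell\rtimes a\mathbb Z$. Here $a=1$ or $a=c\ell^i$, where $c$ is the order of $q'$ modulo $\ell$. In the second case the reduction is $\ell^i$ times the sum of a $\nu$-orbit.

For a given parameter, the possible $\tilde\sigma$ have finitely many restrictions to wild inertia. So they form finitely many classes up to unramified twist, and the depth is bounded. The second claim now follows from 2.1.2. ∎

**B.1.2. Lemma.** *Suppose that $\ell$ does not divide $\prod_{i\le n,\ d\nmid i}(q^i-1)$. Then the parameter $x$ of any irreducible $k$-representation of $G'$ has a balanced weight.*

*Proof.* Consider a $\nu$-orbit that meets $x$. Let $c$ be its size and $f$ the dimension of its members. Choose $\sigma$ in the orbit, with $\sigma\nu^{-1}\not\le x$ if this is possible. Put
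$$\theta(\sigma\nu^i)=\lfloor(i+1)sf\rfloor-\lfloor isf\rfloor\qquad(0\le i<c).$$
If the whole orbit occurs in $x$, then $cf\le n$, and taking determinants gives $q^{cf}\equiv1\pmod\ell$. So $d\mid cf$, and the formula is valid for all $i\in\mathbb Z$. Otherwise, every segment of $x$ in this orbit has its exponents in $[0,c)$.

In both cases a segment with exponents $i,\dots,j-1$ has weight $\lfloor jsf\rfloor-\lfloor isf\rfloor$. This differs from $(j-i)sf$ by less than $1$. By Lemma B.1.1, $x$ is a sum of segments with $s\dim\Delta\in\mathbb Z$. For these, $\theta(\Delta)=s\dim\Delta$. Hence $\theta(x)=sn$. ∎

### B.2 A Nakayama lemma

**B.2.1. Lemma.** *Let $H$ be a finite $R$-algebra and $\Sigma$ a set of simple $H$-modules. Let $\Phi:\mathcal D(H)\to\mathcal D(R)$ be an $R$-linear functor commuting with colimits, such that $\Phi(H)$ has finitely generated total cohomology. If $\Phi$ kills $\Sigma$, then it kills every complex whose cohomology has all its simple subquotients in $\Sigma$.*

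*Proof.* We have $\Phi=\Phi(H)\otimes_H^L-$. The ring $H$ is noetherian and semiperfect, so the complex of right modules $\Phi(H)$ has a minimal projective resolution. For $S$ simple, tensoring this resolution with $S$ gives a complex with zero differentials. So its terms are sums of modules $e_SH$, with $e_S$ the primitive idempotent of some $S\notin\Sigma$. If $A$ is as in the statement, then $e_SA$ is acyclic for all such $S$. ∎

### B.3 The derived category of semistable representations

For the sake of induction, let $G$ now be any product of general linear groups, $x$ a parameter, and $\theta$ any weight. Put $\mu(y)=\theta(y)/\dim y$. Define semistability factor by factor, replacing $s$ by the slope $\mu$ of the corresponding component of $x$. Define $H$, $e$ and $\mathcal D^\theta$ as before.

**B.3.1. Proposition.** *The algebra $H/HeH$ is flat over $\mathcal O$, and $\mathcal D(H/HeH)\to\mathcal D^\theta$ is an equivalence.*

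For quiver Hecke algebras, compare the stratification in [McN].

*Proof.* The inclusion of $\mathcal D^\theta$ in $\mathcal D(H)$ has a left adjoint $\lambda$. The object
$$\lambda(H)=\mathrm{cone}\big(He\otimes^L_{eHe}eH\to H\big)$$
is a compact generator of $\mathcal D^\theta$. Its cohomology groups are finite over $R$, and $H^0\lambda(H)=H/HeH$. It is therefore enough to show that $\lambda(H)\otimes^L_{\mathcal O}k$ lies in degree $0$. From now on we work over $k$ and put $Q=H\otimes k$. We argue by induction on the semisimple rank.

*Step 1: polygons.* A *sequence* $y$ is an ordered decomposition of each component of $x$ into non-zero summands. It determines a standard Levi subgroup and a parameter for it. Let $\mathbf r_y$ be the $y$-part of the normalized Jacquet functor. Its right adjoint is the standard induction $\mathbf i_y$. Its left adjoint is the opposite induction $\bar{\mathbf i}_y$ [DHKM, Cor. 1.3]. All three functors are exact and preserve finite generation.

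In each factor, the values of $(\dim,\theta)$ on the partial sums of $y$ form a polygon. Let $a(y)$ be the total area between the concave hulls of these polygons and their chords. Call $y$ *concave* if the slopes strictly decrease in each factor. If $\mathbf r_yA\ne0$, the same holds for the concave coarsening of $y$ given by the hulls. By Nakayama's lemma, $A$ is semistable if and only if $\mathbf r_yA=0$ for all concave $y$ with $a(y)>0$.

*Step 2: the geometric lemma.* Let $y,y'$ be concave with $a(y')\ge a(y)$, and let $X$ be a semistable representation of the Levi subgroup of $y$. We claim:

> If $y'\ne y$, then $\mathbf r_{y'}\mathbf i_yX=\mathbf r_{y'}\bar{\mathbf i}_yX=0$. Moreover, the unit $X\to\mathbf r_y\bar{\mathbf i}_yX$ is an isomorphism.

Consider a non-zero term in the geometric lemma, in one factor $y=(y_1,\dots,y_r)$. Each partial sum of $y'$ has the form $\sum z_i$, where $z_i\le y_i$ and, by semistability of $X$,
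$$\theta(z_i)\le\mu(y_i)\dim z_i .$$
The corresponding point lies on or below the polygon of $y$. It is a vertex of that polygon only if $z_i=y_i$ up to some index and $z_i=0$ afterwards. The inequality $a(y')\ge a(y)$ forces the polygons to coincide. So $y'=y$, and only the diagonal term $X$ survives. For $\bar{\mathbf i}_y$ this is the term of the open cell, whose inclusion is the unit.

*Step 3: a filtration of $Q$.* List the concave sequences of positive area as $y^1,\dots,y^N$, with non-increasing areas, and abbreviate $\mathbf r_{y^j}$ to $\mathbf r_j$, and so on. Define
$$Q_0=Q,\qquad X_j=\mathbf r_jQ_{j-1},\qquad Q_j=\mathrm{cone}\big(\bar{\mathbf i}_jX_j\to Q_{j-1}\big).$$

We show by induction on $j$ that $X_j$ has semistable cohomology and that $\mathbf r_iQ_j=0$ for $i\le j$. If $X_j$ were not semistable, some refinement of $y^j$ of larger area would give a non-zero Jacquet module of $Q_{j-1}$. Its hull is some $y^i$ with $i<j$, which is a contradiction. The second assertion then follows from Step 2.

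So $Q_N$ is semistable. By adjunction, each $\bar{\mathbf i}_jX_j$ is left orthogonal to semistable complexes. Hence $Q_N=\lambda(Q)$.

Let $B$ be a semistable representation of the Levi subgroup of $y^j$. By Step 2, $R\mathrm{Hom}(\bar{\mathbf i}_iX_i,\mathbf i_jB)=0$ for $i<j$. Therefore
$$R\mathrm{Hom}(X_j,B)=R\mathrm{Hom}(Q_{j-1},\mathbf i_jB)=R\mathrm{Hom}(Q,\mathbf i_jB),$$
which lies in degree $0$. By the induction hypothesis on the rank, $X_j$ is a finitely generated projective object of the semistable category, placed in degree $0$.

Thus $\lambda(Q)$ is the cone of a map $Q'\to Q$, where the module $Q'$ is a successive extension of the $\bar{\mathbf i}_jX_j$. The kernel of this map is semistable. It remains to show that $\bar{\mathbf i}_jX_j$ has no non-zero semistable submodule.

*Step 4: a generic twist.* Suppose that $A$ is such a submodule. By Krull's intersection theorem, $A$ has non-zero image in $\bar{\mathbf i}_jY$ for some finite length quotient $Y$ of $X_j$.

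Let $\chi$ be the $k[[\varepsilon]]$-valued character of the Levi subgroup given by $(1+\varepsilon)^{i\,\mathrm{val}\det}$ on the $i$-th block. Then $Y_\chi=Y\otimes_k\chi$ has the same simple subquotients as $Y$, so it is semistable. By projectivity, $X_j\to Y$ lifts to $Y_\chi$. It follows that, for some simple subquotient $S$ of $Y$, the module $\bar{\mathbf i}_jS_\chi$ has a non-zero semistable submodule $A'$. We may take $A'$ to be stable under $k[[\varepsilon]]$.

Over an algebraic closure of $k((\varepsilon))$, the cuspidal supports of the blocks of $S_\chi$ lie on pairwise distinct $\nu$-lines. So the induced representation is irreducible [MS1], and
$$A'[1/\varepsilon]=\bar{\mathbf i}_jS_\chi[1/\varepsilon].$$
Applying $\mathbf r_j$ gives $0=S_\chi[1/\varepsilon]$, a contradiction. ∎
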